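\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.2em}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cD{\mathcal D}
\def\cB{\mathcal B}
\def\cM{\mathcal M}
\def\bG{\bar G}
\def\bu{\bar u}
\def\Fr{\mathsf F}
\def\bx{\mathbf x}
\def\inv{\mathrm{inv}}
\def\ev{\mathrm{ev}}
\def\wt{\mathbin{\widetilde\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\title[Irreducible modules of skein algebras]{Irreducible modules of Kauffman bracket skein algebras at roots of unity of order divisible by four}
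\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A\in\C$ be a primitive $4N^{\rm th}$ root of unity with $N\geq 3$. We classify the irreducible modules of the Kauffman bracket skein algebra of every compact connected oriented surface, closed or not, and we give the dimension of each module. No condition is imposed on the central character. For spheres with holes this classifies the irreducible modules of the Askey--Wilson algebras of every rank, in their skein form, at these roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected oriented surface of genus $g$. Let $A$ be a nonzero complex number and put $q=A^2$.

\begin{defn}
The {\it Kauffman bracket skein algebra} $\cS=\cS(\Sigma)$ is the $\C$-algebra spanned by the isotopy classes of framed links in $\Sigma\times[0,1]$, subject to the Kauffman relations
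$$
L_\times=A\,L_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=-(q+q^{-1})L.
$$
The product is given by stacking.
\end{defn}

For the four-holed sphere, $\cS$ is obtained from the universal Askey--Wilson algebra $\triangle_q$ by a finite central extension of scalars \cite{BP,CFG}. Spheres with more holes give the Askey--Wilson algebras of higher rank \cite{CL}. When $q$ is a root of unity with $q^4\neq1$, Huang \cite{H} proved that the order of $q^2$ is the largest dimension of an irreducible $\triangle_q$-module. The corresponding number for an arbitrary surface was found in \cite{FKL2}. Behind both results lies the problem, put forward by Bonahon and Wong \cite{BW}, of listing the irreducible modules.

A generic central character carries a single irreducible module \cite{FKL1}, and so does a smooth point of a sliced character variety \cite{GJS,FKL3}. The one-holed torus and the four-holed sphere were studied by explicit formulas in \cite{HP,Ta,Yu}. Reducible characters were examined in \cite{KK}, where the case of central representations is left open, and the related moduli algebras were examined in \cite{BFR2}. The works \cite{GJS,KK} and the main part of \cite{BFR2} exclude the roots $A$ of order divisible by four. These are the roots of the $SU(2)$ Witten--Reshetikhin--Turaev theory. For them we know of no published description of the modules over the singular characters, except on the smallest surfaces.

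From now on $A$ is a primitive $4N^{\rm th}$ root of unity with $N\geq3$, so that $q^N=-1$. Except in Theorem \ref{thm:closed}, the boundary of $\Sigma$ consists of circles $\gamma_0,\ldots,\gamma_n$ with $n\geq0$. Let $\bar\Sigma$ be the capped surface, and regard $\Gamma=H^1(\bar\Sigma;\pm1)$ as a group of characters of $\pi_1(\Sigma)$. Define $T_m$ by $T_m(z+z^{-1})=z^m+z^{-m}$. The center of $\cS$ contains the coordinate ring of $\Hom(\pi_1(\Sigma),SL_2)/\!\!/(SL_2\times\Gamma)$; see \cite{FKL1}, and \S\ref{s:prelim} for our normalization. Thus an irreducible $\cS$-module has a {\it shadow}, which is a semisimple representation $\rho:\pi_1(\Sigma)\to SL_2$ defined up to conjugation and multiplication by $\Gamma$. We call $\rho$ {\it central} if its image lies in $\{\pm1\}$.

\begin{defn}
For $x\in\C^\times$ put $p(x)=-qx-q^{-1}x^{-1}$. If $x^{2N}\neq1$ put $d(x)=N$. If $x^{2N}=1$ write
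$$
x=\varepsilon(x)\,q^{d(x)-1}\qquad\hbox{with $\varepsilon(x)=\pm1$ and $1\leq d(x)\leq N$}.
$$
A {\it label} of a matrix $h\in SL_2\setminus\{\pm1\}$ is a root $p$ of $T_N(p)=(-1)^{N+1}\tr h$. It has {\it value} $p$ and {\it size} $N$. A {\it label} of $h=\pm1$ is a number $x$ with $x^N=h$. It has value $p(x)$ and size $d(x)$.
\end{defn}

If $h=\diag(t,t^{-1})\neq\pm1$, we identify its labels with the roots of $x^N=t$ by means of $p(x)$. Put $(d)_z=1+z+\cdots+z^{d-1}$. Our results are the following three theorems.

\begin{thm}\label{thm:noncentral}
Let $\rho$ be semisimple and not central. Each tuple $\bx=(x_0,\ldots,x_n)$ of labels of $\rho(\gamma_0),\ldots,\rho(\gamma_n)$, of sizes $d_0,\ldots,d_n$, contributes the irreducible $\cS$-modules listed below. On them $\gamma_i$ acts by the value of $x_i$. Every irreducible module with shadow $\rho$ appears exactly once.
\begin{enumerate}
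\item Suppose that $\rho$ is irreducible. The group $\Gamma_\rho=\{h\in\Gamma\mid h\rho\cong\rho\}$ has order $1$, $2$ or $4$, and in the last case every $\rho(\gamma_i)$ is $\pm1$. Put $D=2^gN^{3g-3}d_0\cdots d_n$. Then $\bx$ contributes
$$
\begin{array}{ll}
\hbox{one module of dimension $D$}&\hbox{if $|\Gamma_\rho|=1$};\\
\hbox{two modules of dimension $D/2$}&\hbox{if $|\Gamma_\rho|=2$};\\
\hbox{four modules of dimension $D/4$}\quad&\hbox{if $|\Gamma_\rho|=4$ and $\varepsilon(x_0)\cdots\varepsilon(x_n)=1$};\\
\hbox{one module of dimension $D/2$}&\hbox{if $|\Gamma_\rho|=4$ and $\varepsilon(x_0)\cdots\varepsilon(x_n)=-1$}.
\end{array}
$$
\item Suppose that $\rho=\diag(t,t^{-1})$ for a character $t$ with $t^2\neq1$. Write
\begin{equation}\label{e:poly}
(2N)^g\,(N)_z^{2g-2}\,(d_0)_z\cdots(d_n)_z=\sum_{m=0}^s c_mz^m\qquad(c_s\neq0).
\end{equation}
Call $m\in\{0,\ldots,s\}$ {\rm admissible} if $q^{2(m+g-1)}=x_0\cdots x_n$. If $t^2\notin\Gamma$, then $\bx$ contributes one module of dimension $c_m$ for each admissible $m$. If $t^2\in\Gamma$, it contributes one module of dimension $c_m$ for each admissible $m<s/2$, and two modules of dimension $c_m/2$ if $m=s/2$ is admissible.
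\end{enumerate}
\end{thm}

When $g=0$ at least two sizes in (ii) equal $N$. So (\ref{e:poly}) is always a polynomial, and all the $c_m$ are positive. For the central shadows we use the Verlinde numbers
$$
v(a_0,\ldots,a_n)=\Bigl(\frac N2\Bigr)^{g-1}\sum_{j=1}^{N-1}\Bigl(\sin\frac{j\pi}N\Bigr)^{1-2g-n}\prod_{i=0}^n\sin\frac{(a_i+1)j\pi}N
$$
and the Weyl characters $\chi_\lambda=(z^{\lambda+1}-z^{-\lambda-1})/(z-z^{-1})$. For $0\leq b\leq N-2$ and $j\geq0$, put $b_j=Nj+b$ if $j$ is even and $b_j=Nj+N-2-b$ if $j$ is odd.

\begin{thm}\label{thm:central}
Every irreducible $\cS$-module with a central shadow appears exactly once in the following list.
\begin{enumerate}
\item The Witten--Reshetikhin--Turaev spaces of $\Sigma$ with colors $0\leq a_0,\ldots,a_n\leq N-2$ and nonzero dimension $v(a_0,\ldots,a_n)$.
\item One module for each choice of signs $\varepsilon_1,\ldots,\varepsilon_n$, integers $0\leq a_1,\ldots,a_n\leq N-1$ and an integer $\lambda$ such that
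\begin{equation}\label{e:range}
N-1\leq\lambda\leq 2g(N-1)+\sum a_i,\qquad \lambda\equiv\sum a_i\pmod 2.
\end{equation}
On it $\gamma_i$ acts by $\varepsilon_ip(q^{a_i})$ for $i\geq1$, and $\gamma_0$ acts by $\varepsilon_1\cdots\varepsilon_n\,p(q^\lambda)$. Write
$(2N)^g\chi_{N-1}^{2g}\chi_{a_1}\cdots\chi_{a_n}=\sum_\kappa\nu(\kappa)\chi_\kappa$. If $N$ divides $\lambda+1$, the dimension is $\nu(\lambda)$. Otherwise $\lambda=b_j$ with $j\geq1$, and the dimension is
\begin{equation}\label{e:dim}
\sum_{i\geq j}(-1)^{i-j}\nu(b_i)-\left(\binom{2g-1}{g-j}-\binom{2g-1}{g-j-1}\right)v(b,a_1,\ldots,a_n).
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:closed}
Let $n=0$. The irreducible modules of $\cS(\bar\Sigma)$ are the modules of Theorem \ref{thm:noncentral} with $\rho(\gamma_0)=1$ and $x_0=1$, the module of Theorem \ref{thm:central}{\rm(i)} with $a_0=0$, and the modules of Theorem \ref{thm:central}{\rm(ii)} with $\lambda\equiv-2\pmod{2N}$.
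\end{thm}

For example, the closed torus has two modules of dimensions $N-1$ and $N+1$ over the central shadow, two modules of dimension $N$ over each of three further shadows, and one module of dimension $2N$ over every other shadow. Changing the signs of the generators gives $\triangle_q\cong\triangle_{-q}$, so over $\C$ the case $g=0$, $n=3$ covers all the roots of unity in \cite{H}. We do not treat other orders of $A$ or fields of positive characteristic.

In \S\ref{s:prelim} we collect the known facts that we use and realize $\cS$ as the invariants of a moduli algebra $\cL$. In \S\ref{s:ideal} we pass from $\cS$-modules to equivariant $\cL$-modules. In \S\ref{s:fiber} we determine the fibers of $\cL$, and in \S\ref{s:mult} we compute the resulting multiplicity spaces. The splitting of these spaces under the stabilizer of the shadow is the subject of \S\ref{s:stab}. In \S\ref{s:central} we treat the central shadows. The three theorems are proved in \S\ref{s:proof}.

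\section{Preliminaries}\label{s:prelim}

Put $G=SL_2$ and $\bG=PGL_2$, and let $\T\subset\bG$ be the diagonal torus. Let $U=U_q(\mathfrak{sl}_2)$ be generated by $e,f,k^{\pm1}$, with
\begin{gather*}
ke=q^2ek,\qquad kf=q^{-2}fk,\qquad ef-fe=\frac{k-k^{-1}}{q-q^{-1}},\\
\Delta(e)=1\otimes e+e\otimes k,\qquad\Delta(f)=k^{-1}\otimes f+f\otimes1,\qquad\Delta(k)=k\otimes k.
\end{gather*}
Its Casimir element is $\Lambda=(q-q^{-1})^2fe+qk+q^{-1}k^{-1}$. The elements $e^N,f^N,k^N$ are central, and their coproducts have the same form as those of $e,f,k$. For suitable nonzero constants $c,c'$ the {\it Frobenius matrix}
$$
\Fr=\begin{pmatrix}k^N&ce^N\\ c'f^Nk^N&k^{-N}+cc'e^Nf^N\end{pmatrix}
$$
has determinant $1$ and trace $-T_N(\Lambda)$. For $h$ in the {\it big cell} $\{h\in G\mid h_{11}\neq0\}$, let $U_h$ be the quotient of $U$ by $\Fr=h$. The quotients $u=U_1$ and $\bu=U_1\times U_{-1}$ are Hopf algebras.

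\begin{lem}[\cite{DK}]\label{lem:DK}
$U_h$ is a Frobenius algebra of dimension $N^3$. Its simple modules correspond to the labels of $h$. The dimension is the size of the label, and $-\Lambda$ acts by its value. For diagonal $h$, the module with label $x$ is the simple module $X(x)$ of highest $k$-eigenvalue $x$.
\end{lem}

Let $\cC$ be the ribbon category of locally finite type 1 modules over Lusztig's divided power form of $U$. Write $L(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$ for its simple, costandard and indecomposable tilting modules. The powers of $V=L(1)$ form the Temperley--Lieb category. Put $M^\inv=\Hom_\cC(1,M)$, and let $M^U$ denote the invariants under $U$ alone. We use the following standard facts \cite{An}.

\begin{lem}\label{lem:C}
\begin{enumerate}
\item For $0\leq a\leq N-1$ we have $L(a)=\nabla(a)=T(a)$, and this module restricts to $X(q^a)$. Moreover $L(a+Nm)=L(a)\otimes L(Nm)$, and the $L(Nm)$ obey the Clebsch--Gordan rule. The module $L(N)$ restricts to $X(-1)^{\oplus2}$.
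\item The indecomposable projective objects are the $T(\lambda)$ with $\lambda\geq N-1$. They are the injective hulls of the simple objects, they are summands of modules $L(N-1)\otimes V^{\otimes s}$, and they are projective over $\bu$.
\item If $N\mid\lambda+1$, then $T(\lambda)=L(\lambda)$ has character $\chi_\lambda$. For $j\geq1$ the module $T(b_j)$ has character $\chi_{b_j}+\chi_{b_{j-1}}$ and socle $L(b_{j-1})$. The character of $L(b_j)$ is $\sum_{i\leq j}(-1)^{j-i}\chi_{b_i}$.
\end{enumerate}
\end{lem}

Let $\cC^\ev\subset\cC$ consist of the modules with even weights. On these, $U$ acts through $u$.

\begin{lem}[\cite{AG,Ne}]\label{lem:deeq}
The objects of $\cC$ on which $U$ acts trivially form a copy of $\mathrm{Rep}\,\bG$, generated by $L(2N)$. The group $\bG$ acts on the category of $u$-modules by tensor autoequivalences that preserve dimensions, and $\cC^\ev$ is the category of equivariant objects.
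\end{lem}

For a closed subgroup $H\subset\bG$, let $\cC_H$ be the category of $H$-equivariant $u$-modules. If $M\in\cC_H$ then $M^U$ is an $H$-module. The objects of $\cC_\T$ are the $u$-modules graded by even weights.

Mark an interval on $\gamma_0$, and present $\Sigma$ as a disc with $2g+n$ bands. The bands give simple based loops $\alpha_1,\beta_1,\ldots,\alpha_g,\beta_g,\gamma_1,\ldots,\gamma_n$, and the boundary loop is
\begin{equation}\label{e:bdry}
\partial=\gamma_0^{-1}=[\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]\,\gamma_1\cdots\gamma_n.
\end{equation}
Let $\cL$ be the moduli algebra, or stated skein algebra, of the marked surface. It is an algebra in $\cC^\ev$. We denote it by $\cO$ for the annulus and by $\cD$ for the one-holed torus. An {\it equivariant module} is a left $\cL$-module in $\cC$. Write the $R$-matrix as $\sum R'\otimes R''$, and write $\wt$ for the braided tensor product of algebras. The facts in the next lemma hold over $\Z[A^{\pm1}]$, hence at our root of unity.

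\begin{lem}[\cite{Al,BFR1,BZ1,BZ2,CoL,Ma}]\label{lem:L}
\begin{enumerate}
\item $\cO$ is the space of matrix coefficients of $\cC$. The coefficients of the $V^{\otimes j}$ with $j\leq m$ span a subobject $\cO_{\leq m}$, and $\cO_{\leq m}/\cO_{\leq m-1}=\nabla(m)\otimes\nabla(m)$. As an algebra, $\cO$ is the subalgebra of $U$ generated by the coefficients $k,e,fk,\Lambda$ of $V$, with the adjoint action. We have $\Delta(\cO)\subset U\otimes\cO$. The core curve is $-\Lambda$, and for $M\in\cC$ the action $\cO\otimes M\to M$ is a morphism in $\cC$.
\item Embeddings of marked surfaces induce morphisms of algebras. In particular a simple based loop $\alpha$ gives $\mu_\alpha:\cO\to\cL$. The bands give $\cL\cong\cO^{\otimes(2g+n)}$ as an object, and $\cL=\cD^{\wt g}\wt\cO^{\wt n}$ as an algebra. A tangle with $s$ ends on the marked interval gives a morphism $V^{\otimes s}\to\cL$, compatibly with stacking.
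\item The moment map $\mu=\mu_\partial$ satisfies $\mu(a)b=\sum(a_{(1)}\cdot b)\,\mu(a_{(2)})$. The moment map of a boundary connected sum is $(\mu'\otimes\mu'')\underline\Delta$, where $\underline\Delta(a)=\sum a_{(1)}S(R'')\otimes R'\cdot a_{(2)}$.
\item Let $Y$ be a $\cD$-module on which $\mu_\alpha(k)$ is invertible, regarded as a $U$-module through $\mu_\alpha$. Then $Y\otimes V\cong Y\oplus Y$ as $U$-modules. {\rm(}This is the cross relation of the Heisenberg double.{\rm)}
\item The skein module of the handlebody in which the $\alpha_j$ bound discs is an equivariant $\cD^{\wt g}$-module $\cO^{\otimes g}$. On it the $\beta_j$ act by multiplication, and $\mu(a)$ acts as $a\in U$.
\end{enumerate}
\end{lem}

Call an equivariant module {\it strict} if $\mu(a)$ acts as $a$ for all $a\in\cO$. For any equivariant module $M$, the vectors $\mu(a)m-a\cdot m$ span an equivariant submodule by (i) and (iii). The quotient $M^{\rm str}$ is strict.

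We next describe the Frobenius part of $\cL$; compare \cite{BL,GJS}. The entries of $\Fr$ are the coefficients of $L(N)$. They generate $\C[G]\subset\cO$, with $\bG$ acting by conjugation, and $\cO$ is finite over $\C[G]$. Its fibers have dimension $N^3$: this follows from Lemmas \ref{lem:DK} and \ref{lem:deeq}, since every conjugacy class meets the big cell. On $L(Nm)\otimes V$ the $R$-matrix reduces to its diagonal part. So a strand colored by $L(Nm)$ passes through a strand colored by $V$ at the cost of $(-1)^m$. Consequently
$$
Z=\C[\mathcal R],\qquad \mathcal R=\bG^{2g}\times G^n=\Hom(\pi_1(\Sigma),G)/\Gamma,
$$
is a central subalgebra of $\cL$ over which $\cL$ is finite. We use the same letter $\rho$ for a representation and for its image in $\mathcal R$.

Since $L(2N)$ is transparent, its holonomy is multiplicative. Hence $\Ad\mu_\alpha(\Fr)$ is the function $\Ad\rho(\alpha)$. A knot $K$ colored by $L(2N)$ is the function $\tr\Ad\rho(K)$. Equivalently,
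\begin{equation}\label{e:thread}
\hbox{$K$ threaded by $T_{2N}$}\ =\ (\tr\rho(K))^2-2.
\end{equation}
The loop $\partial$ passes twice through each band of a handle, so the entries of $\mu(\Fr)$ lie in $Z$. Thus $\mu(\Fr)=\pm\rho(\partial)$, with a constant sign because $\mathcal R$ is connected. The sign is $+$, as one sees at $\rho=1$ on the handlebody module.

\begin{lem}\label{lem:inv}
For every $s$, the skein module of tangles with $s$ ends is $\Hom_\cC(V^{\otimes s},\cL)$. In particular $\cS=\cL^\inv$.
\end{lem}
\begin{proof}
Filter both sides by the numbers $m_j$ of strands in the bands. On the left, the graded piece is spanned by the Temperley--Lieb diagrams from $V^{\otimes s}$ to $\bigotimes_j(V^{\otimes m_j})^{\otimes2}$ in which no arc has both ends on one foot of a band. The functor $\Hom_\cC(V^{\otimes s},-)$ is exact on modules with a good filtration. So the graded piece on the right is $\Hom_\cC(V^{\otimes s},\bigotimes_j\nabla(m_j)^{\otimes2})$. The kernel of $V^{\otimes m}\to\nabla(m)$ has a good filtration, and it contains the images of the excluded arcs. Hence the diagrams span this space. Their number and the dimension of the space are independent of $q$, and they agree for generic $q$. So the diagrams form a basis.
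\end{proof}

It follows that $\cS$ is finite over its central subalgebra $Z^{\bG}$, so its irreducible modules are finite-dimensional. The action of $Z^{\bG}$ defines the shadow.

\section{The ideal of projective colors}\label{s:ideal}

For an equivariant module $M$, let $I(M)\subset M^\inv$ consist of the morphisms $1\to M$ that factor through a finite-dimensional projective object. This is an $\cS$-module, and $J=I(\cL)$ is an ideal of $\cS$. By Lemmas \ref{lem:C}(ii) and \ref{lem:inv}, the ideal $J$ is spanned by the skeins that contain the $(N-1)^{\rm st}$ Jones--Wenzl projector. The next lemma is a variant of the usual argument for truncation by an idempotent.

\begin{lem}\label{lem:trunc}
The map $M\mapsto I(M)$ is a bijection from the simple equivariant modules with $I(M)\neq0$ to the irreducible $\cS$-modules not annihilated by $J$.
\end{lem}
\begin{proof}
If $w\in M^\inv$ generates $M$, every morphism from a projective object to $M$ lifts along $\cL\to M$, $b\mapsto bw$. Hence
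\begin{equation}\label{e:Jw}
I(M)=Jw.
\end{equation}
If $M$ is simple, this holds for every nonzero $w\in I(M)$. So $I(M)$ is zero, or is irreducible and not annihilated by $J$.

Suppose that $M\not\cong M'$ are simple and that an isomorphism $I(M)\to I(M')$ sends $w\neq0$ to $w'$. Then $(w,w')$ generates $M\oplus M'$. By (\ref{e:Jw}) the space $I(M)\oplus I(M')$ lies in the graph of the isomorphism, which is absurd.

Finally let $\cS/\mathfrak l$ be irreducible and not annihilated by $J$. If $\cL\mathfrak l=\cL$, finitely many elements of $\mathfrak l$ define a surjection $\cL^{\oplus s}\to\cL$, and lifting along it gives $J\subset\mathfrak l$. This is excluded. So $\cL/\cL\mathfrak l$ has a simple equivariant quotient $M$. The image $w$ of $1$ satisfies $\cS w\cong\cS/\mathfrak l$, and $I(M)=Jw=\cS w$.
\end{proof}

\begin{lem}\label{lem:WRT}
The irreducible $\cS/J$-modules are those of Theorem \ref{thm:central}{\rm(i)}. Their shadows are central.
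\end{lem}
\begin{proof}
The quotient $\cS/J$ is the reduced skein module of $\Sigma\times[0,1]$, which is the TQFT space of the double of $\Sigma$ \cite{Si}. By the gluing theorem \cite{BHMV}, it is the product of the endomorphism algebras of the spaces of $\Sigma$ with colored boundary; see also \cite{AS}. This proves the first claim. The polynomial $T_{2N}-2$ is divisible by the Chebyshev polynomial of $L(N-1)$. So (\ref{e:thread}) gives $(\tr\rho(K))^2=4$ for every knot $K$. Then $\Ad\rho$ is semisimple with the character of a trivial representation, so $\rho$ is central.
\end{proof}

Let $\rho$ be semisimple. Write $\Omega\subset\mathcal R$ for its closed orbit, $I_\Omega\subset Z$ for the ideal of $\Omega$, and $H\subset\bG$ for its stabilizer. For a $Z$-module $M$ let $M_\rho$ be the fiber at $\rho$. Then $\cL_\rho$ is an algebra in $\cC_H$, and $H$ acts on the algebra
$$
\cB=\cL_\rho^U.
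$$
A {\it module at $\rho$} means a finite-dimensional $u$-module with a compatible action of $\cL_\rho$.

\begin{lem}\label{lem:support}
If $M$ is simple and $I(M)\neq0$ has shadow $\rho$, then $I_\Omega M=0$.
\end{lem}
\begin{proof}
The module $M$ is finite over $Z$, and $Z^{\bG}$ acts on it by the character of $\rho$. Its support is closed and $\bG$-stable, so it contains $\Omega$. By Nakayama's lemma the equivariant submodule $I_\Omega M$ is proper.
\end{proof}

\begin{prop}\label{prop:reduce}
Suppose that $\rho$ is not central.
\begin{enumerate}
\item Every module at $\rho$ is projective over $u$.
\item If $M$ is equivariant and $I_\Omega M=0$, then $I(M)=M^\inv=(M_\rho^U)^H$.
\item The map $\cS\to\cB^H$ is onto, and the irreducible $\cS$-modules with shadow $\rho$ are the simple $\cB^H$-modules.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathfrak m\subset Z^{\bG}$ be the ideal of $\rho$. By Lemma \ref{lem:WRT} the finite-dimensional algebra $\cS/(J+\mathfrak m\cS)$ has no simple module, so it is zero. Thus the unit of $\cL/\mathfrak m\cL$ factors through a projective object $P$. Any module $M$ over $\cL/\mathfrak m\cL$, in $\cC$ or in $u$-modules, is then a summand of $P\otimes M$. This gives (i) and the first equality in (ii). It also shows that taking $U$-invariants is exact on such modules. So in (ii), $M^U$ is a $\bG$-equivariant sheaf on $\Omega=\bG/H$ with fiber $M_\rho^U$. Its invariant sections are $(M_\rho^U)^H$.

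Applying (ii) and (\ref{e:Jw}) to $\cL/I_\Omega\cL$ shows that $\cS\to\cB^H$ is onto, with kernel $(I_\Omega\cL)^\inv$. By Lemmas \ref{lem:trunc}--\ref{lem:support}, this kernel annihilates every irreducible module with shadow $\rho$.
\end{proof}

\section{The fibers of the moduli algebra}\label{s:fiber}

We begin with Alekseev's change of variables \cite{Al}, in the form given by Majid's transmutation \cite{Ma}.

\begin{lem}\label{lem:unbraid}
Let $\cL'$ and $\cL''$ be moduli algebras, and let $\hat\cL'$ be obtained from $\cL'$ by inverting $\mu'(k)$. Then
$$
\phi(b'\otimes b'')=\sum b'\mu'(R'')\otimes R'\cdot b''
$$
is an algebra isomorphism from $\hat\cL'\wt\cL''$ to the ordinary tensor product $\hat\cL'\otimes\cL''$. It sends the moment map to $(\mu'\otimes\mu'')\Delta$, and it preserves $\hat\cL'\otimes I$ for every subobject $I\subset\cL''$. It also preserves the localized algebra $Z'\otimes Z''$.
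\end{lem}
\begin{proof}
The element $\mu'(k)^N$ is central, and $\mu'$ extends to $U\to\hat\cL'$. In the $R$-matrix, put the divided powers of $e$ in $R'$ and the ordinary powers of $f$ in $R''$. On a vector of weight $2j$ in $\cL''$ the diagonal part contributes $k^j$ to $R''$. So the sum is finite and well defined, and $R^{-1}$ gives the inverse map. Multiplicativity follows from Lemma \ref{lem:L}(iii) and the identities $(\Delta\otimes1)R=R_{13}R_{23}$ and $(1\otimes\Delta)R=R_{13}R_{12}$. The identity $(1\otimes S^{-1})R=R^{-1}$ gives $\phi\underline\Delta=\Delta$. The claim on $I$ is clear. The weights of $Z''$ are divisible by $2N$, and $e$ annihilates $Z''$. So only $k^{\pm N}$ and $f^N$ occur in $R''$ when $b''\in Z''$, which proves the last claim.
\end{proof}

The same computation shows that a tensor product of strict modules is strict. For odd order the next lemma is contained in \cite{GJS}, where it is proved by means of Poisson orders.

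\begin{lem}\label{lem:handle}
Let $\rho=(\alpha,\beta)\in\bG^2$, and suppose that $[\alpha,\beta]$ lies in the big cell. Then $\cD_\rho=\End(Y)$ with $\dim Y=2N^3$. If $\alpha$ lies in the big cell, then $\mu_\alpha$ makes $Y$ the regular module of $U_\alpha\times U_{-\alpha}$.
\end{lem}
\begin{proof}
Dehn twists replace $\alpha$ by $\alpha\beta$, or $\beta$ by $\beta\alpha$, and they fix $\mu$. Suppose that $\alpha_{11}=0$. After the second move, if necessary, we have $\beta_{21}\neq0$, and then $(\alpha\beta)_{11}\neq0$. So we may assume that $\alpha$ lies in the big cell.

Let $Y$ be a simple $\cD_\rho$-module, viewed through $\mu_\alpha$ as a module over $Q=U_\alpha\times U_{-\alpha}$. By Lemma \ref{lem:L}(iv) and the Krull--Schmidt theorem, $Y\otimes L(N-1)\cong Y^{\oplus N}$. Since $L(N-1)$ is projective over $\bu$, tensor-Hom adjunction shows that $Y$ is projective over $Q$. Hence $m(X)=\dim\Hom_U(Y,X)$ is additive on $Q$-modules $X$, and $m(X\otimes V)=2m(X)$.

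If $X,X'$ are simple $Q$-modules, then $\Hom_\C(X,X')$ is a $\bu$-module. Every simple $\bu$-module occurs in a power of $V$. By adjunction, $X'$ occurs in $X\otimes V^{\otimes s}$ for some $s$. The Perron--Frobenius theorem now gives $m(X)=c\dim X$ for a constant $c>0$. Therefore $\dim Y=c\dim Q=2cN^3$.

We claim that $c\geq1$. If $\alpha$ is central, take $X$ of dimension one. Otherwise consider the pair of pants spanned by $\alpha$ and $\beta\alpha^{-1}\beta^{-1}$, whose boundary loop is $\partial$. By Lemma \ref{lem:unbraid} it provides a second action of $U$ on $Y$, commuting with the first and having noncentral Frobenius matrices. By Lemma \ref{lem:DK}, $N$ divides $m(X)=cN$ for every simple $X$. This proves the claim. Since $\dim\cD_\rho=(2N^3)^2$, we get $c=1$ and $\cD_\rho=\End(Y)$.
\end{proof}

For $\rho=(1,1)$, the fiber of the handlebody module is $\bu$ with the adjoint action. It is strict of dimension $2N^3$, so it is the module $Y$.

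\begin{lem}\label{lem:graded}
If $\alpha,\beta$ are diagonal, then $Y$ is graded. Counting down from the top weight in steps of $2$, its Poincar\'e polynomial is $2N(N)_z^2$, and $\mu(k)$ acts on the top component by $q^{-2}$.
\end{lem}
\begin{proof}
The grading of $\End(Y)$ comes from a grading of $Y$, say with polynomial $P$. The PBW basis of $U$ gives $P(z)P(z^{-1})=(2N)^2(N)_z^2(N)_{1/z}^2$. The irreducible factors of $(N)_z$ over $\mathbb Q$ are self-reciprocal, so $P=2N(N)_z^2$. On the top component $\mu(k)$ is a scalar whose $N^{\rm th}$ power is $1$. This scalar also gives the action of $\mu(k)$ on the top weight space of $\cD_\rho$, so it is continuous in $\rho\in\T^2$. Hence it is constant, and at $\rho=(1,1)$ it equals $q^{2(N-1)}=q^{-2}$.
\end{proof}

Say that $\rho$ is in {\it general position} if it sends into the big cell each of the $g+n$ initial products of the factors in (\ref{e:bdry}). Every orbit contains such a point, and diagonal points are in general position. We assume general position unless otherwise stated.

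\begin{prop}\label{prop:fiber}
There is an isomorphism
$$
\cL_\rho\cong\End(Y_1)\otimes\cdots\otimes\End(Y_g)\otimes U_{h_1}\otimes\cdots\otimes U_{h_n}
$$
under which $\mu$ is given by the iterated coproduct. Here $\dim Y_j=2N^3$ and $h_i$ is conjugate to $\rho(\gamma_i)$. If $\rho$ is diagonal, the isomorphism is graded, $h_i=\rho(\gamma_i)$, and the $Y_j$ are as in Lemma \ref{lem:graded}.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:unbraid} to one factor after another, and use Lemma \ref{lem:handle}. The map $\phi$ preserves the ideals of the closed $\bG$-stable subsets in each factor. So $h_i$ has the trace of $\rho(\gamma_i)$, and it is central exactly when $\rho(\gamma_i)$ is. If $\rho$ is diagonal, then $\mu'(f^N)$ vanishes at each step. In that case $\phi$ only rescales the weight spaces of $Z''$, which does not move a diagonal point.
\end{proof}

Thus the simple $\cL_\rho$-modules are the modules
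$$
Y=Y_1\otimes\cdots\otimes Y_g\otimes X_1\otimes\cdots\otimes X_n,
$$
where $X_i$ is the simple module attached to a label $x_i$ of $\rho(\gamma_i)$. On any module at $\rho$, the formula $a\triangleright m=\sum\mu(Sa_{(1)})(a_{(2)}\cdot m)$ defines an action of $U$. It commutes with $\cL_\rho$, and $a\cdot m=\sum\mu(a_{(1)})(a_{(2)}\triangleright m)$. So a module at $\rho$ on which $\cL_\rho$ acts through $\End(Y)$ has the form $Y\otimes X_0$, where $X_0$ is dual to a $U_{\rho(\partial)}$-module. The radical of $\cL_\rho$ is $U$-stable, because the action is inner. Hence the simple modules at $\rho$ are the $Y\otimes X_0$ with $X_0$ simple. These $X_0$ correspond to the labels $x_0$ of $\rho(\gamma_0)$. Define
$$
E(\bx)=(Y\otimes X_0)^U.
$$

\begin{prop}\label{prop:B}
If $\rho$ is not central, the nonzero $E(\bx)$ are the simple $\cB$-modules, each listed once. On $E(\bx)$ the curve $\gamma_i$ acts by the value of $x_i$.
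\end{prop}
\begin{proof}
By Proposition \ref{prop:reduce}(i), taking invariants is exact on modules at $\rho$. Hence $\cB\to\prod_Y\End_U(Y)$ is onto, with nilpotent kernel. For the same reason $\Hom_U(X,Y)=(Y\otimes X^*)^U$ is exact in $X$, so $Y$ is injective over $U_{\rho(\partial)}$. The simple $\End_U(Y)$-modules are therefore the nonzero spaces $\Hom_U(X,Y)$ with $X$ simple. Finally $\gamma_0=-\mu(\Lambda)$, and for $i\geq1$ the curve $\gamma_i$ is $-\Lambda$ in the factor $U_{h_i}$.
\end{proof}

\section{The multiplicity spaces}\label{s:mult}

The projective cover of the trivial $u$-module is also its injective hull. So $\dim M^U=\dim\Hom_U(M,\C)$ whenever $M$ is a projective $u$-module.

\begin{lem}\label{lem:three}
Let $X_1,X_2,X_0$ be finite-dimensional $U$-modules on which $\Fr$ acts by scalars, such that $U$ acts on $M=X_1\otimes X_2\otimes X_0$ through $u$. Suppose that $X_1$ is simple of dimension $N$, with a vector $w_1\neq0$ such that $ew_1=0$ and $kw_1=y_1w_1$. Suppose that $X_2$ has a basis $w_2,ew_2,\ldots,e^{N-1}w_2$ with $kw_2=y_2w_2$. Then $\dim\Hom_U(M,\C)$ is the multiplicity of $(y_1y_2)^{-1}$ as an eigenvalue of $k$ on $X_0$.
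\end{lem}
\begin{proof}
Put $M'=X_2\otimes X_0$. The module $X_1$ is induced from $\C w_1$. By Frobenius reciprocity, $\Hom_U(M,\C)$ is dual to the $y_1^{-1}$-eigenspace of $k$ on $M'/eM'$. The element $e^N$ vanishes on $M$ and on $X_1$, hence on $M'$. Moreover $e^j(w_2\otimes w)=e^jw_2\otimes k^jw$ plus terms involving lower powers of $e$ on $w_2$. So $M'$ is free over $\C[e]/(e^N)$ on $w_2\otimes X_0$, and $M'/eM'\cong w_2\otimes X_0$.
\end{proof}

Call a representation of the one-holed torus {\it quaternionic} if $\alpha$, $\beta$ and $\alpha\beta$ have trace zero. We then conjugate it so that $\alpha$ is diagonal. Note that $[\alpha,\beta]=-1$.

\begin{lem}\label{lem:quat}
Let $Y\otimes X_0$ be a module at the quaternionic representation. Then $\dim(Y\otimes X_0)^U=2\dim X_0$. Each eigenvalue of the curve $\alpha$ on this space has the form $-(y+y^{-1})$, where $y^{-2}$ is an eigenvalue of $k$ on $X_0$.
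\end{lem}
\begin{proof}
Restrict $Y$ to the pair of pants in the proof of Lemma \ref{lem:handle}. By that lemma $Y=\bigoplus_xX(x)\otimes X'_x$, where $x^{2N}=-1$ and $\dim X'_x=N$. The two factors have the same Frobenius matrix, because the first is $\pm\diag(\sqrt{-1},-\sqrt{-1})$ and their product is $-1$. They have the same Casimir value, because the two loops are freely isotopic. Hence $X'_x=X(x)$.

Apply Lemma \ref{lem:three} with $w_2$ the lowest vector, so that $y_2=q^2x$. The summand indexed by $x$ contributes the multiplicity of $y^{-2}$ in $X_0$, where $y=qx$, and $\alpha$ acts on it by $-(y+y^{-1})$. As $x$ varies, $y^{-2}$ runs twice through the roots of $z^N=-1$. These include all eigenvalues of $k$ on $X_0$.
\end{proof}

\begin{prop}\label{prop:irr}
If $\rho$ is irreducible, then $\dim M^U=N^{-3}\dim M$ for every module $M$ at $\rho$. In particular $\dim E(\bx)=2^gN^{3g-3}d_0\cdots d_n$.
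\end{prop}
\begin{proof}
We prove the first claim without assuming general position. By Lemma \ref{lem:deeq} it is invariant under conjugation of $\rho$. By Proposition \ref{prop:reduce}(i) it may be checked on composition factors. Hence it suffices to prove it for a marked subsurface on which $\rho$ remains irreducible.

There is such a subsurface with two bands. Indeed, suppose that any two of the band loops share an eigenline. Then three of them have eigenlines $\{\ell_2,\ell_3\}$, $\{\ell_1,\ell_3\}$, $\{\ell_1,\ell_2\}$, with $\ell_1,\ell_2,\ell_3$ distinct. In the surface formed by these three bands, slide one band over another one with an adjacent foot. The new loop shares no eigenline with the third band.

Suppose that this subsurface is a one-holed torus. Let $a,b,c$ be the traces of $\alpha,\beta,\alpha\beta$, and let $\kappa=a^2+b^2+c^2-abc-2\neq2$ be the boundary trace. The complement of $\alpha$ is a pair of pants with boundary traces $a,a,\kappa$. The restriction to it is reducible only if $(\kappa-2)(\kappa+2-a^2)=0$. If this happens for all three curves, then $a^2=b^2=c^2=\kappa+2$ and $abc=2a^2$. Since $\kappa\neq2$, this forces $a=b=c=0$. That case is covered by Lemma \ref{lem:quat}.

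It remains to treat a pair of pants. Conjugate so that $\rho(\gamma_1)$ is lower triangular and $\rho(\partial)$ is upper triangular. This is general position, and neither matrix is diagonal. A simple module at $\rho$ is $X_1\otimes X_2\otimes X_0$, with three factors of dimension $N$. The element $e^N$ vanishes on $X_1$ but not on $X_1\otimes X_2$. Hence $e$ is invertible on $X_2$ and on $X_0$. So Lemma \ref{lem:three} applies, and $k$ has $N$ distinct eigenvalues on $X_0$. The space of invariants has dimension $1$, as required.
\end{proof}

\begin{prop}\label{prop:diag}
Let $\rho$ be diagonal and not central. The nonzero homogeneous components of $E(\bx)$ are indexed, in order, by the admissible $m$, and they have dimensions $c_m$.
\end{prop}
\begin{proof}
Grade $M=Y\otimes X_0$ by depth below the top. By Lemma \ref{lem:graded}, its Poincar\'e polynomial is $(N)_z^2\sum c_mz^m$, and $k$ acts in depth $j$ by $q^{-2g-2j}x_0\cdots x_n$. The module $M$ is projective. The indecomposable graded projective $u$-modules have distinct highest weights, so $M$ is determined by its character.

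Let $P_j$ be the $u$-module induced from the character of $k$ in depth $j$. It is projective, with Poincar\'e polynomial $z^{j-N+1}(N)_z^2$. It has no invariants unless the character is trivial, and then $P_j^U$ is a line in depth $j$. Thus $M\cong\bigoplus_mP_{m+N-1}^{\oplus c_m}$. The character of $k$ in depth $m+N-1$ is trivial exactly when $m$ is admissible.
\end{proof}

\section{The action of the stabilizer}\label{s:stab}

In this section $\rho$ is not central. For $\sigma\in H$ there is a unique $h_\sigma\in\Gamma$ with $\sigma\rho\sigma^{-1}=h_\sigma\rho$. If $\rho$ is irreducible, then $\sigma\mapsto h_\sigma$ is an isomorphism $H\to\Gamma_\rho$. So $H$ is an elementary abelian $2$-subgroup of $\bG$, of order at most $4$. If $|H|=4$, then $\rho$ takes values in the quaternion group over $H$, and each $\rho(\gamma_i)$ is central because it commutes with that group. If $\rho=\diag(t,t^{-1})$, then $H=\T$ when $t^2\notin\Gamma$, and $H$ is the normalizer of $\T$ when $t^2\in\Gamma$. Let $H^\circ$ be the identity component of $H$.

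\begin{lem}\label{lem:units}
For every character of $H/H^\circ$, the algebra $\cB$ has a unit on which $H$ acts by that character.
\end{lem}
\begin{proof}
Let $\beta$ be one of the $2g$ handle loops. The image of $\mu_\beta(\C[G])$ in $\cL_\rho$ lies in $\cB$, and it is the algebra of functions on the two points $\pm\rho(\beta)$. The function with values $1$ and $-1$ is a unit, on which $\sigma$ acts by $h_\sigma(\beta)$. These characters separate the elements of $H/H^\circ$, so they generate its character group.
\end{proof}

\begin{lem}\label{lem:fixed}
The group $H$ fixes the isomorphism class of every simple $\cB$-module.
\end{lem}
\begin{proof}
The curves $\gamma_i$ are $H$-invariant elements of $\cB$. They determine $x_i$ when $\rho(\gamma_i)\neq\pm1$. Suppose that $\rho(\gamma_i)=\pm1$. Let $X$ be a simple $\bu$-module and let $\mathfrak a\subset\cO$ be its annihilator. Up to the sign automorphism of $\cO$, which negates $k,e,fk,\Lambda$, this is the annihilator of some $L(a)$. So $\mathfrak a$ is a subobject.

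If $i\geq1$, the ideal $\cB\cap\cL_\rho\mu_{\gamma_i}(\mathfrak a)\cL_\rho$ is $H$-stable. It annihilates $E(\bx)\neq0$ exactly when $X_i\cong X$. Hence $H$ preserves the set of simple $\cB$-modules that come from a given $Y$.

If $i=0$, then $\cL_\rho/\mu(\mathfrak a)\cL_\rho$ is a left $\cB$-module in $\cC_H$. So its set of composition factors is $H$-stable. This set consists of the nonzero spaces $\Hom_U(Y,X)^*$, as $Y$ varies. Each $Y$ is projective over $U_{\rho(\partial)}$, since it is injective. So for fixed $Y$ and varying $X$, these spaces run once through the simple $\End_U(Y)$-modules. The lemma follows.
\end{proof}

Thus $H$ acts projectively on each nonzero $E(\bx)$.

\begin{prop}\label{prop:klein}
Suppose that $|H|=4$. The projective action of $H$ on $E(\bx)$ lifts to a linear action if and only if $\varepsilon(x_0)\cdots\varepsilon(x_n)=1$.
\end{prop}
\begin{proof}
{\it Step 1: there is a strict $\cD$-module whose fiber at the quaternionic representation is the simple module $Y$.} The skein algebra of the one-holed torus is generated by three curves, with the relation $A\alpha\beta-A^{-1}\beta\alpha=(A^2-A^{-2})\gamma$ and its cyclic permutations \cite{BP}. So it has a one-dimensional module on which all three curves act by $A+A^{-1}$. Since $T_{2N}(A+A^{-1})=-2$, the shadow is quaternionic by (\ref{e:thread}).

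By \S\ref{s:ideal} this module is $(M_\rho^U)^H$ for a simple equivariant module $M$ with $I_\Omega M=0$. Lemma \ref{lem:units} gives $\dim M_\rho^U=4$. By Lemma \ref{lem:quat}, $M_\rho=Y\otimes X_0$, where $\dim X_0=2$ and $k$ has an eigenvalue $q^{\pm1}$ on $X_0$. The simple $\bu$-modules of dimension at most $2$ are $X(\pm1)$ and $X(\pm q)$. As $N\geq3$, we conclude that $X_0=X(q)=V$. The fiber of $(M\otimes V)^{\rm str}$ is the tensor product of $Y$ with the coinvariants of $V\otimes V$, so it is $Y$.

{\it Step 2: there is a strict $\cD^{\wt g}$-module $\cM$ whose fiber at $\rho$ is $Y_1\otimes\cdots\otimes Y_g$.} On the handles, the map $\Ad\rho$ to $H$ is given by two independent classes in $H^1(\bar\Sigma;\Z/2)$. The mapping class group of the handles maps onto $Sp_{2g}(\Z/2)$. By Witt's theorem we may assume one of two things. Either all $\Ad\rho(\alpha_j)$ are trivial, or the first handle is quaternionic and $\Ad\rho$ is trivial on the others. In the first case take the handlebody module, whose fiber has dimension $(2N^3)^g$. In the second case take the tensor product of the module of Step 1 with $\bu^{\otimes(g-1)}$.

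{\it Step 3.} The sign automorphism of the $i^{\rm th}$ factor $\cO$ extends to an automorphism of $\cL$ in $\cC$. It changes the signs of $x_i$ and $x_0$. So we may assume that $X_i=L(a_i)$ for all $i\geq1$. Then $\cM'=\cM\otimes L(a_1)\otimes\cdots\otimes L(a_n)$ is a strict $\cL$-module with fiber $Y$.

If $x_0=q^{a_0}$ with $0\leq a_0\leq N-1$, then $Y\otimes X_0$ is the fiber of $\cM'\otimes L(a_0)$. This fiber lies in $\cC_H$, so $H$ acts linearly on $E(\bx)$.

If $x_0=-q^{a_0}$, the fiber of $\cM'\otimes L(a_0)\otimes L(N)^*$ lies in $\cC_H$, and its invariants are $E(\bx)\otimes\C^2$. The algebra $\End(L(N))\in\mathrm{Rep}\,\bG$ acts equivariantly on the right, through the factor $\C^2$. So the product of the projective classes of $E(\bx)$ and $\C^2$ is trivial. The class of $\C^2$ is that of the inclusion $H\subset PGL_2$, which is nontrivial.
\end{proof}

\section{The central shadows}\label{s:central}

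Regard $\bu$ as an object of $\cC$ under the adjoint action. For $0\leq a_i\leq N-1$ put
$$
Y(\mathbf a)=\bu^{\otimes g}\otimes L(a_1)\otimes\cdots\otimes L(a_n).
$$
This is a strict $\cL$-module. Its character is $\sum\nu(\kappa)\chi_\kappa$, since the character of $\bu$ is $2N\chi_{N-1}^2$.

\begin{prop}\label{prop:central}
The irreducible $\cS$-modules that have a central shadow and are not annihilated by $J$ correspond to the triples $(\varepsilon,\mathbf a,\lambda)$ such that $\varepsilon\in\{\pm1\}^n$, $\lambda\geq N-1$ and $T(\lambda)$ is a summand of $Y(\mathbf a)$. The dimension is the multiplicity of this summand. The curves $\gamma_i$ act as stated in Theorem \ref{thm:central}{\rm(ii)}.
\end{prop}
\begin{proof}
By Proposition \ref{prop:fiber}, the quotient of $\cL$ by the ideal of all central points is $\End(\bu^{\otimes g})\wt\bu^{\wt n}$. The algebra $\bu$ modulo its radical is the product of the algebras $\End(L(a))$ and their twists by the sign automorphism, and the projections are morphisms in $\cC$. So the above quotient maps onto $\prod_{\varepsilon,\mathbf a}\End(Y(\mathbf a))$, and the kernel is a nilpotent subobject. Its simple equivariant modules are therefore the sign twists of the modules $Y(\mathbf a)\otimes X^*$ with $X\in\cC$ simple.

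The space $I(Y(\mathbf a)\otimes X^*)$ consists of the morphisms $X\to Y(\mathbf a)$ that extend to the injective hull $T(\lambda)$ of $X$. An extension of a nonzero morphism is injective, so it splits. Hence the dimension of this space is the multiplicity of $T(\lambda)$. Now apply Lemmas \ref{lem:trunc} and \ref{lem:support}. The action of the curves follows from strictness.
\end{proof}

\begin{lem}\label{lem:range}
For $\lambda\geq N-1$, the module $T(\lambda)$ is a summand of $Y(\mathbf a)$ if and only if {\rm(\ref{e:range})} holds.
\end{lem}
\begin{proof}
Necessity follows from the weights. The block $\End(L(N-1))$ is a summand of $\bu$ with the same highest weight. So it suffices to treat a product $Y'\otimes L(a)$ of modules $L(a_i)$ with all $a_i\leq N-1$. We use induction on the number of factors. Let $s$ be the highest weight of $Y'$.

If $s\leq N-1$, then $L(s)$ is a summand of $Y'$, and characters show that $T(\lambda)$ is a summand of $L(s)\otimes L(a)$. Suppose that $s\geq N$. If $\lambda-a\geq N-1$, then $T(\lambda-a)$ is a summand of $Y'$, and $T(\lambda)$ is the top summand of $T(\lambda-a)\otimes L(a)$. Otherwise $\lambda=N-1+r$ with $0\leq r<a$. By induction $Y'$ has the summand $T(N-1)$ or $T(N)$, according to the parity of $s$. The product of this summand with $L(a)$ has character $\chi_{N-1}\chi_a$ or $\chi_{N-1}\chi_1\chi_a$. It contains $T(\lambda)$, because $T(N-1+j)$ has character $\chi_{N-1}(z^j+z^{-j})$ for $1\leq j\leq N$.
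\end{proof}

The next lemma is the even order analogue of a theorem of Ostrik \cite{Os}. His proof also uses a bound on the degree of a polynomial in the Casimir element.

\begin{lem}\label{lem:adjoint}
In $\cC$, the module $\bu$ is the direct sum of a projective module and
$$
\bigoplus_{0\leq 2i\leq N-2}\bigl(L(2i)^{\oplus2}\oplus L(2N-2-2i)\bigr)^{\oplus(N-1-2i)}.
$$
\end{lem}
\begin{proof}
We recall from \cite{FGST} that the center of $\bu$ has weight zero and dimension $3N-1$. It has a basis consisting of the $N+1$ block idempotents and one element $w_X$ for each simple module $X$ of dimension less than $N$. The element $w_X$ maps the projective cover of $X$ onto its socle and annihilates the other indecomposable projectives. The subalgebra $\C[\Lambda]$ has dimension $2N$. It is spanned by the idempotents and, for each block with two simple modules $X,X'$, the element $w_X+w_{X'}$. Here $\dim X+\dim X'=N$.

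The center is $\bu^U$, and it has weight zero, so it equals $\bu^\inv$. The Hopf algebra $\bu$ is unimodular. So an integral of its dual gives a nondegenerate form $\bu\otimes\bu\to\C$ that is $U$-invariant and has weight zero. Then $(\bu^*)^U$ has weight zero, so the integral is a morphism in $\cC$. Hence $\bu$ is self-dual in $\cC$.

Fix $i$ with $0\leq2i\leq N-2$. Put $r=N-1-2i$ and $T=T(2N-2-2i)$. The character of $\bu$ shows that its component $C$ in the linkage class of $2i$ has the composition factors of $T^{\oplus 2N}$. These are $4N$ copies of $L(2i)$ and $2N$ copies of $L(2N-2-2i)$. Apart from these components, only the projective module $L(N-1)$ can occur in $\bu$.

For central $w$, the element $we^i$ is a highest weight vector of weight $2i$. If it is nonzero it generates a copy of $L(2i)$. The kernel of $w\mapsto we^i$ is spanned by the $2i$ elements $w_X$ with $\dim X\leq i$, and it meets $\C[\Lambda]$ trivially. So $L(2i)$ occurs at least $3N-1-2i=2N+r$ times in the socle of $C$.

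Put $j=N-1-i$. The matrix coefficients of the simple module $L(j)$ give an embedding of $L(j)\otimes L(j)$ in $\cO_{\leq j}$, and hence an embedding of its top summand $T$. By the good filtration of Lemma \ref{lem:L}(i), the highest weight vectors of weight $2i$ in $\cO_{\leq j}$ are spanned by the $\Lambda^me^i$ with $m\leq j-i=r$. So the socle of $T$ is generated by $\varphi(\Lambda)e^i$ for a nonzero polynomial $\varphi$ of degree at most $r$. Multiply this embedding by $\Lambda^m$ for $0\leq m<2N-r$ and project to $\bu$. We get a map $T^{\oplus(2N-r)}\to C$ that is injective on the socle. Hence it is a split injection.

A complement $C'$ has $2r$ composition factors $L(2i)$, and all of them lie in its socle. By the Krull--Schmidt theorem $C'$ is self-dual, so they all lie in its top as well. Thus $L(2i)^{\oplus2r}$ splits off. The rest has $r$ composition factors $L(2N-2-2i)$, and it is semisimple because simple modules have no self-extensions.
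\end{proof}

\begin{prop}\label{prop:formula}
The multiplicity of $T(\lambda)$ in $Y(\mathbf a)$ is the dimension stated in Theorem \ref{thm:central}{\rm(ii)}.
\end{prop}
\begin{proof}
Write $\approx$ for isomorphism up to projective summands. Put $\mathcal V=\bigoplus_{a=0}^{N-2}L(a)^{\otimes2}$ and $\omega=L(N-2)$. The fusion rules give $L(b)\otimes\omega\approx L(N-2-b)$, and they show that $L(2i)$ occurs $N-1-2i$ times in the nonprojective part of $\mathcal V$. So Lemma \ref{lem:adjoint} says that
$$
\bu\approx\mathcal V\otimes\bigl(1\oplus1\oplus\omega\otimes L(N)\bigr).
$$
By the Clebsch--Gordan rule, the $g^{\rm th}$ power of the second factor is $\approx\bigoplus_l(\omega^{\otimes l}\otimes L(Nl))^{\oplus m_l}$. Here $m_l$ is the coefficient of $y^{g-l}$ in $(1-y^2)(1+y)^{2g}$. By the Verlinde formula, $L(b)$ occurs $v_b=v(b,a_1,\ldots,a_n)$ times as a summand of $\mathcal V^{\otimes g}\otimes L(a_1)\otimes\cdots\otimes L(a_n)$. Hence
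$$
Y(\mathbf a)\approx\bigoplus_{b=0}^{N-2}\ \bigoplus_{l\geq0}L(b_l)^{\oplus v_bm_l}.
$$
Now compare characters by means of Lemma \ref{lem:C}(iii). If $N\mid\lambda+1$, the multiplicity of $T(\lambda)$ is $\nu(\lambda)$. Otherwise let $t_j$ be the multiplicity of $T(b_j)$. For $j\geq1$ we have
$$
\nu(b_j)=t_j+t_{j+1}+v_b\sum_{l\geq j}(-1)^{l-j}m_l.
$$
Taking the alternating sum gives
$$
t_j=\sum_{i\geq j}(-1)^{i-j}\nu(b_i)-v_b\sum_{l\geq j}(-1)^{l-j}(l-j+1)m_l.
$$
The last sum is the coefficient of $y^{g-j}$ in $(1-y)(1+y)^{2g-1}$. This is (\ref{e:dim}).
\end{proof}

\section{Proofs of Theorems \ref{thm:noncentral}--\ref{thm:closed}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:noncentral}]
Choose $\rho$ in general position. The group $H$ is reductive. By Proposition \ref{prop:B} and Lemma \ref{lem:fixed}, the algebra $\cB^H$ maps onto $\prod_\bx\End(E(\bx))^H$ with nilpotent kernel. By Proposition \ref{prop:reduce}(iii), it remains to find the simple modules of each $\End(E(\bx))^H$.

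(i): Here $H\cong\Gamma_\rho$, and $\dim E(\bx)=D$ by Proposition \ref{prop:irr}. Suppose that the action on $E(\bx)$ lifts to a linear one. This is automatic for $|H|\leq2$, and Proposition \ref{prop:klein} decides it for $|H|=4$. Then the simple modules are the eigenspaces of $H$. The units of Lemma \ref{lem:units} permute them transitively, so there are $|H|$ of them, each of dimension $D/|H|$. If the action does not lift, then $E(\bx)=\C^2\otimes E'$ and $\End(E(\bx))^H=\End(E')$. This gives one module of dimension $D/2$.

(ii): The simple modules of $\End(E(\bx))^\T$ are the homogeneous components $E_m$ of Proposition \ref{prop:diag}. This settles the case $t^2\notin\Gamma$. If $t^2\in\Gamma$, then $x_i^2=q^{2d_i-2}$ for all $i$. It follows that $m$ is admissible if and only if $s-m$ is. The nontrivial element of $H/\T$ reverses the grading of $\End(E(\bx))$, so it interchanges $\End(E_m)$ and $\End(E_{s-m})$. For $m<s/2$ this pair gives one simple module of dimension $c_m$. On $\End(E_{s/2})$ the element acts as conjugation by an involution. By Lemma \ref{lem:units} the two eigenspaces of that involution have the same dimension.
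\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
Lemma \ref{lem:WRT} gives the modules annihilated by $J$. The others are given by Proposition \ref{prop:central}, Lemma \ref{lem:range} and Proposition \ref{prop:formula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The map $\cS\to\cS(\bar\Sigma)$ is onto, and its kernel $\mathfrak k$ is spanned by the differences arising from sliding one strand over the added disc \cite{HoP}. For a coefficient $a\in V^*\otimes V\subset\cO$, put $\eta(a)=\mu(a)-\epsilon(a)$, where $\epsilon$ is the counit. Cut the strand at the marked interval and use Lemma \ref{lem:inv}. This shows that $\mathfrak k$ is the image of
$$
(\cL\otimes V^*\otimes V)^\inv\to\cS,\qquad b\otimes a\mapsto b\,\eta(a).
$$

Let $M$ be a simple equivariant module and let $0\neq w\in I(M)$. If $M$ is strict, then $\eta(a)w=0$ for all $a$, so $\mathfrak k$ annihilates $I(M)$. Conversely, if $\eta(a)w=0$ for all $a$, then $M=\cL w$ is strict by Lemma \ref{lem:L}(iii). So if $M$ is not strict, the map $\cL\otimes V^*\otimes V\to M$, $b\otimes a\mapsto b\,\eta(a)w$, is nonzero and hence onto. Since $w$ factors through a projective object, it lifts along this map, and $w\in\mathfrak kw$. Therefore $I(M)$ is an $\cS(\bar\Sigma)$-module exactly when $M$ is strict.

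Suppose that the shadow is not central. If $M$ is strict, every composition factor $Y\otimes X_0$ of $M_\rho$ has $X_0$ trivial, so $I(M)$ has the label $x_0=1$. Conversely, if $x_0=1$, then each $\eta(a)$ annihilates $E(\bx)$, and so does $\mathfrak k$.

Suppose that the shadow is central. The module $Y(\mathbf a)\otimes X^*$ is strict exactly when $U$ acts trivially on $X$, that is, when $X=L(2Nj)$ for some $j\geq0$. The injective hull of this module is $T(2Nj+2N-2)$.

Finally, the space of Theorem \ref{thm:central}(i) with $a_0=0$ is the TQFT space of $\bar\Sigma$. For $1\leq a_0\leq N-2$ the curve $\gamma_0$ acts by $p(q^{a_0})\neq-q-q^{-1}$, so that space is not an $\cS(\bar\Sigma)$-module.
\end{proof}

\end{document}
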